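\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{definition*}{Definition}
\newtheorem*{problem*}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Sim}{\mathcal{S}}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Soap-Film Singularities and the Least Density\\ of the Simplex Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
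The singularities of soap films in $\R^n$ have not been classified for $n\geq 4$. We determine the least dense singularity among those forced by the topology of the cells. If no small perturbation can prevent $q$ cells from meeting, then the film has a point of density at least $\Theta_q=\sqrt{\pi}\,\mathbb{E}\max(g_1,\ldots,g_q)$, the density of the cone over the regular simplex; here the $g_i$ are independent standard Gaussians. This point can be chosen so that, in case of equality, all of its tangent cones are simplex cones. The result holds in every dimension and for any number of cells, assuming only that the mean curvature is bounded.

It follows that the simplex cone uniquely minimizes density among stationary cones whose chambers lie in open half-spaces, and that every foam with bounded cells in $\R^n$ contains points of density at least $\Theta_{n+1}$. The same method yields a sharp Willmore inequality for quadruple bubbles in $\R^3$. The corresponding questions without any topological hypothesis are left open.
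\end{abstract}

\section{Introduction}

Let $U\subset\R^n$ be open, $n\geq 2$. An \emph{$N$-partition} $\Omega=(\Omega_1,\ldots,\Omega_N)$ of $U$ consists of disjoint Borel sets of locally finite perimeter, called cells, which cover $U$ up to a null set. Null cells are allowed. The \emph{interface measure} and the \emph{closed cells} are:
\[
\mu_\Omega:=\frac12\sum_{i=1}^N|D\mathbf{1}_{\Omega_i}|\;,\qquad K_i:=\{x\in U \;;\; |\Omega_i\cap B(x,r)|>0\ \ \forall r>0\}.
\]

A \emph{film} in $U$ is a pair $(V,\Omega)$, where $\Omega$ is a partition and $V$ is an integral $(n-1)$-varifold in $U$, so that for some $\Lambda\geq 0$:
\begin{equation}\label{eq:film}
\|V\|\geq\mu_\Omega \quad\text{and}\quad |\delta V(X)|\leq\Lambda\int|X|\,d\|V\|\quad\forall X\in C^1_c(U;\R^n).
\end{equation}
It is \emph{stationary} if $\Lambda=0$. A bubble cluster in equilibrium is a film, with $V$ given by its interfaces. The inequality $\|V\|\geq\mu_\Omega$ also admits multiple sheets and sheets which separate nothing. The \emph{density} at $x$ is:
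\[
\Theta_V(x):=\lim_{r\to0}\theta_V(x,r)\;,\qquad\theta_V(x,r):=\frac{\|V\|(B(x,r))}{\omega_{n-1}r^{n-1}},
\]
where $\omega_{n-1}$ is the volume of the unit ball in $\R^{n-1}$.

\begin{definition*}[Simplicial film]
Let $2\leq q\leq n+1$, and let $a_1,\ldots,a_q\in\R^n$ be unit vectors forming a regular simplex centered at the origin. The sets
\[
S_i:=\{x\in\R^n\;;\;\scalar{a_i,x}>\scalar{a_j,x}\ \ \forall j\neq i\},
\]
labelled in any order and possibly supplemented by null cells, form a $q$-simplicial partition. Together with its multiplicity-one interfaces, it is a stationary film, called $q$-simplicial. Its density at the origin is denoted by $\Theta_q$.
\end{definition*}

For $q=2,3,4$ these are the plane, the triple junction and the tetrahedral junction of Plateau's laws. As we verify in Section \ref{sec:light}:
\begin{equation}\label{eq:Thetaq}
\Theta_q=\sqrt{\pi}\;\mathbb{E}\max(g_1,\ldots,g_q).
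\end{equation}
Thus $\Theta_2=1$, $\Theta_3=3/2$, $\Theta_4\simeq1.8245$, $\Theta_5\simeq2.0613$, and $\Theta_q\sim\sqrt{2\pi\log q}$. In this work we address the following:

\begin{problem*}[Least Density Problem]
Suppose that $q$ cells of a film are forced to meet. Must the film have a point of density at least $\Theta_q$? Is the simplicial film the only singularity attaining this bound?
\end{problem*}

\subsection{Earlier and related work}

\begin{itemize}
\item In $\R^3$, Taylor \cite{Taylor} proved that the three cones of Plateau's laws are the only minimizing ones, so the possible densities are $\Theta_2,\Theta_3,\Theta_4$.
\item In $\R^n$, the simplicial films are minimizing by Lawlor--Morgan \cite{LM}, and regularity near the first three is due to Simon \cite{SimonCyl} and Colombo--Edelen--Spolaor \cite{CES}. When $n\geq 4$ there are other minimizing cones, such as Brakke's cone over the hypercube \cite{BrakkeCubes}, and no complete list is known.
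\item For cones over \emph{smooth} minimal hypersurfaces, topology is known to control density. Ilmanen--White \cite{IW} obtained the asymptotically sharp lower bound $\sqrt2$ for topologically non-trivial area-minimizing cones, and Bernstein--Wang \cite{BW} treated non-minimizing cones in low dimensions. Both arguments use mean curvature flow.
\item The Gaussian multi-bubble problem was solved by Milman--Neeman \cite{MNGauss}. The Euclidean and spherical ones were recently solved for up to $n+1$ bubbles; see Wang \cite{Wang} and Lu--Wang--Wang--Xia--Zhang \cite{LWWXZ}. These theorems bound the area in terms of prescribed volumes, whereas in our problem no volumes are given.
\end{itemize}

We know of no earlier sharp density bound of this kind for $q\geq5$.

\subsection{The simplex cone has least density}

A \emph{stationary cone} is a stationary film in $\R^n$ which is invariant under dilations. The simplest case of our result reads as follows.

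\begin{theorem}\label{thm:cones}
Let $(V,\Omega)$ be a stationary cone in $\R^n$ with any finite number of cells. Assume that each $K_i\setminus\{0\}$ lies in an open half-space whose boundary passes through the origin. Then $\Theta_V(0)\geq\Theta_{n+1}$, with equality if and only if the cone is $(n+1)$-simplicial.
\end{theorem}

This covers every stationary cone whose closed cells are convex and contain no line. In spherical terms, the simplicial partition has least area among stationary partitions of $\Sp^{n-1}$ whose closed cells lie in open hemispheres.

For the general statement we must say when cells are forced to meet. We use the usual notion from dimension theory. Write $K_i^\delta:=\{x\;;\;\dist(x,K_i)<\delta\}$.

\begin{definition}[Order]\label{def:order}
A partition $\Omega$ has order at least $q$ on a compact set $C\subset U$ if there is a $\delta>0$ with the following property: whenever $C$ is covered by relatively open sets $O_i\subset C\cap K_i^\delta$, $i=1,\ldots,N$, some point belongs to $q$ of them.
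\end{definition}

A \emph{tangent film} at $x$ is a subsequential limit of the images of $(V,\Omega)$ under $y\mapsto(y-x)/s$ as $s\to0$. For a stationary film in $\R^n$ we set $\Theta_V(\infty):=\lim_{r\to\infty}\theta_V(0,r)$.

\begin{theorem}\label{thm:main}
Let $2\leq q\leq n+1$, and let $(V,\Omega)$ be a film in $U\subset\R^n$ whose partition has order at least $q$ on a compact set $C\subset U$.
\begin{enumerate}[(i)]
\item There is a point $x\in C$ at which either $\Theta_V(x)>\Theta_q$, or else $\Theta_V(x)=\Theta_q$ and every tangent film is $q$-simplicial.
\item If $U=\R^n$ and the film is stationary, then $\Theta_V(\infty)\geq\Theta_q$, with equality if and only if it is a translate of a $q$-simplicial film.
\end{enumerate}
\end{theorem}

Section \ref{sec:order} gives criteria for verifying the hypothesis. It holds, for instance, for any partition homeomorphic to a $q$-simplicial one. It also holds automatically in a foam.

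\begin{corollary}\label{cor:foam}
Consider a locally finite partition of $\R^n$ into cells of diameter at most $D$, whose interfaces form a film in every ball. Let $2\leq q\leq n+1$. Then every closed flat $(q-1)$-dimensional disc of radius $R>D$ contains a point of density at least $\Theta_q$.

In particular, these points form a set of Hausdorff dimension at least $n+1-q$, and every closed ball of radius $R>D$ contains a point of density at least $\Theta_{n+1}$.
\end{corollary}

\subsection{A Willmore inequality for quadruple bubbles}

Let $\Omega$ be a partition of $\R^3$ with all cells but one bounded. Let $V$ be a compactly supported integral $2$-varifold with $\|V\|\geq\mu_\Omega$ and $\delta V(X)=-\int\scalar{H,X}\,d\|V\|$ for some $H\in L^2(\|V\|)$. The interfaces of a piecewise smooth cluster obeying Plateau's laws are an example.

The Li--Yau inequality \cite{LY} bounds $\frac14\int|H|^2$ from below by $4\pi$ times the density at any point. For a cluster obeying Plateau's laws this gives at best $4\pi\Theta_4\simeq22.93$. We improve it to the optimal constant for quadruple bubbles.

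Lift $\Omega$ to $\Sp^3$ by inverse stereographic projection, and let $\hat\Omega$ be the partition of $\R^4$ into the cones over the lifted cells. We call $\Omega$ a \emph{standard quadruple bubble} if its lift is a M\"obius image of the trace on $\Sp^3$ of a $5$-simplicial partition.

\begin{theorem}\label{thm:Willmore}
If $\hat\Omega$ has order at least $5$ on the closed unit ball of $\R^4$, then:
\[
\frac14\int|H|^2\,d\|V\|\;\geq\;4\pi\Theta_5\simeq25.90 .
\]
Equality holds if and only if $\Omega$ is a standard quadruple bubble and $\|V\|=\mu_\Omega$.
\end{theorem}

By Lemma \ref{lem:parity}, the hypothesis holds whenever the cluster has the local topology of Plateau's laws and some four cells share an odd number of tetrahedral points. The interfaces may have any genus.

\subsection{The difficulty and the method}

An isoperimetric inequality at the vertex does not suffice to prove Theorem \ref{thm:cones}, since some cells may have tiny solid angle. To see this, divide $\Sp^2$ into three equal lunes and cut off a small cap at each pole. All five closed cells lie in open hemispheres, yet the total length is close to $3\pi<2\pi\Theta_4$. Stationarity must therefore be used.

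We use it to move away from the vertex. By monotonicity, the density at the vertex dominates the Gaussian area about \emph{every} center and at every scale. If some cell had Gaussian measure greater than $1/q$ at each center, we would obtain a cover of multiplicity at most $q-1$, which the order hypothesis forbids. At a center with no such cell, the Gaussian multi-bubble theorem and a convexity argument give the sharp bound.

Choosing a center by a topological argument goes back to Hersch \cite{Hersch} and Li--Yau \cite{LY}, and the supremum of the Gaussian areas is the entropy of Colding--Minicozzi \cite{CM}. The vector of cell volumes along M\"obius and heat-kernel families is also studied in \cite{Wang,LWWXZ}, where it serves to prove isoperimetric inequalities.

\section{Preliminaries}\label{sec:prelim}

\subsection{Monotonicity and blow-ups}

Under \eqref{eq:film}, the function $r\mapsto e^{\Lambda r}\theta_V(x,r)$ is non-decreasing as long as $\overline{B}(x,r)\subset U$ \cite[\S17]{SimonGMT}. Hence the density exists and is upper semi-continuous. For a stationary film in $\R^n$ it follows that:
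\begin{equation}\label{eq:mono}
\theta_V(x,r)\leq\Theta_V(\infty)\qquad\forall x\in\R^n,\ r>0.
\end{equation}

We write $(V^{x,s},\Omega^{x,s})$ for the image of a film under $y\mapsto(y-x)/s$. Films are said to converge if the varifolds converge and the cells converge in $L^1_{loc}$.

\begin{lemma}\label{lem:blowup}
Let $(V,\Omega)$ be a film in $U$, let $x_j\to x\in U$ and $s_j\to0$. Then a subsequence of $(V^{x_j,s_j},\Omega^{x_j,s_j})$ converges to a stationary film $(V',\Omega')$ in $\R^n$ with $\Theta_{V'}(\infty)\leq\Theta_V(x)$.
\end{lemma}

\begin{proof}
For any $\rho>0$ and all small $R>0$, monotonicity gives:
\[
\limsup_j\theta_V(x_j,s_j\rho)\leq e^{\Lambda R}\limsup_j\theta_V(x_j,R)\leq e^{\Lambda R}\,\frac{\|V\|(\overline B(x,R))}{\omega_{n-1}R^{n-1}}.
\]
The right-hand side tends to $\Theta_V(x)$ as $R\to0$. The rescaled varifolds therefore have locally bounded mass, and they satisfy \eqref{eq:film} with constant $\Lambda s_j\to0$. By Allard's compactness theorem \cite{Allard}, a subsequence converges to a stationary integral varifold $V'$, and $\theta_{V'}(0,\rho)\leq\Theta_V(x)$ for all $\rho$.

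The perimeters of the cells are locally bounded as well, so along a further subsequence the cells converge to a partition $\Omega'$ \cite[Chapter 12]{Maggi}. Lower semi-continuity of perimeter gives $\mu_{\Omega'}\leq\|V'\|$.
\end{proof}

\subsection{Gaussian area}

Let $\gamma_{x,r}$ be the Gaussian probability measure with mean $x$ and covariance $r^2\,\mathrm{Id}$, and let $\gamma:=\gamma_{0,1}$. The Gaussian area of a Radon measure $\nu$ on $\R^n$ is:
\[
G_\nu(x,r):=(2\pi r^2)^{-\frac{n-1}{2}}\int e^{-|y-x|^2/2r^2}\,d\nu(y).
\]
We abbreviate $G(\Omega):=G_{\mu_\Omega}(0,1)$. This is $\sqrt{2\pi}$ times the total Gaussian perimeter of $\Omega$, and it is unchanged when all cells are multiplied by a Euclidean factor.

Since $e^{-t^2/2}=\int_t^\infty se^{-s^2/2}\,ds$, we have:
\begin{equation}\label{eq:average}
G_\nu(x,r)=\int_0^\infty\frac{\nu(B(x,rs))}{\omega_{n-1}(rs)^{n-1}}\,d\sigma(s)\;,\qquad d\sigma(s):=\frac{\omega_{n-1}}{(2\pi)^{\frac{n-1}{2}}}\,s^ne^{-s^2/2}\,ds.
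\end{equation}
Testing on a hyperplane through $x$ shows that $\sigma$ is a probability measure. In particular, the Gaussian area of a cone about its vertex equals its density there.

\subsection{The Gaussian multi-bubble theorem}

Our main external input is the following.

\begin{theorem}[Milman--Neeman \cite{MNGauss}]\label{thm:MN}
Let $2\leq N\leq m+1$, and let $v_1,\ldots,v_N>0$ sum to $1$. Each $N$-simplicial partition of $\R^m$ has exactly one translate whose cells have Gaussian measures $v_1,\ldots,v_N$. Up to null sets, these translates are precisely the minimizers of $G(\Omega)$ among $N$-partitions of $\R^m$ with $\gamma(\Omega_i)=v_i$.
\end{theorem}

When all the $v_i$ are equal, the translate in question is the simplicial partition itself.

\section{Partitions with no heavy cell}\label{sec:light}

The point of the next proposition is that the number of cells is arbitrary.

\begin{proposition}\label{prop:light}
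Let $2\leq q\leq n+1$, and let $\Omega$ be a partition of $\R^n$ with $\gamma(\Omega_i)\leq1/q$ for all $i$. Then $G(\Omega)\geq\Theta_q$, with equality if and only if $\Omega$ is $q$-simplicial up to null sets.
\end{proposition}

\begin{proof}
Discard the null cells, so that $v_i:=\gamma(\Omega_i)>0$ for $i=1,\ldots,N$ and $N\geq q$. Multiplying by a Euclidean factor and applying Theorem \ref{thm:MN}, we obtain $G(\Omega)\geq G(T)$, where $T$ is the partition of $\R^N$ given by
\[
T_i:=\{y\in\R^N\;;\;y_i+b_i>y_j+b_j\ \ \forall j\neq i\},
\]
and $b\in\R^N$ is chosen so that $\gamma(T_i)=v_i$.

The outer normal of $T_i$ along its interface with $T_j$ is $(e_j-e_i)/\sqrt2$. By the divergence theorem, $\int_{T_i}y_i\,d\gamma$ is thus $1/\sqrt2$ times the Gaussian perimeter of $T_i$. Summing over $i$ counts each interface twice, and so:
\begin{equation}\label{eq:moment}
G(T)=\sqrt\pi\sum_{i=1}^N\int_{T_i}y_i\,d\gamma.
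\end{equation}
The case $N=q$, $b=0$ proves \eqref{eq:Thetaq}. In particular, $\Theta_q$ is strictly increasing in $q$.

Now let $f_1,\ldots,f_N\geq0$ be measurable functions on $\R^N$ with $\sum_if_i=1$ and $\int f_i\,d\gamma=v_i$. Then:
\begin{equation}\label{eq:bathtub}
\sum_i\int f_i\,y_i\,d\gamma\;\leq\;\int\max_i(y_i+b_i)\,d\gamma-\scalar{b,v}\;=\;\sum_i\int_{T_i}y_i\,d\gamma,
\end{equation}
and equality forces $f_i=\mathbf1_{T_i}$ almost everywhere.

The extreme points of the polytope $\{v\;;\;0\leq v_i\leq1/q,\ \sum_iv_i=1\}$ are the vectors $\frac1q\mathbf1_A$ with $|A|=q$. Write $v=\sum_A\lambda_A\frac1q\mathbf1_A$ as a convex combination. For $i\in A$, let $f^A_i$ be the indicator of $\{y\;;\;y_i>y_j\ \forall j\in A\setminus\{i\}\}$, and for $i\notin A$ let $f_i^A=0$. The functions $f_i:=\sum_A\lambda_Af^A_i$ are admissible in \eqref{eq:bathtub}, and for them its left-hand side equals $\mathbb{E}\max(g_1,\ldots,g_q)$. By \eqref{eq:moment}, we conclude that $G(\Omega)\geq G(T)\geq\Theta_q$.

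If equality holds, then each $f_i$ takes only the values $0$ and $1$ almost everywhere, so only one $\lambda_A$ is non-zero. Hence $N=q$ and $v_i=1/q$ for all $i$. The equality case of Theorem \ref{thm:MN}, applied in $\R^n$, shows that $\Omega$ is $q$-simplicial. The converse is immediate.
\end{proof}

\begin{corollary}\label{cor:entire}
Let $2\leq q\leq n+1$, and let $(V,\Omega)$ be a stationary film in $\R^n$ with $\max_i\gamma_{z,r}(\Omega_i)\leq1/q$ for some $z\in\R^n$ and $r>0$. Then $\Theta_V(\infty)\geq\Theta_q$. If equality holds, the film is the translate by $z$ of a $q$-simplicial film.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:light} to $\Omega^{z,r}$, and then use \eqref{eq:average} and \eqref{eq:mono}:
\[
\Theta_q\leq G_{\mu_\Omega}(z,r)\leq G_{\|V\|}(z,r)\leq\Theta_V(\infty).
\]
Equality in the first step identifies $\Omega$. Equality in the second gives $\|V\|=\mu_\Omega$, since the Gaussian weight is positive. An integral varifold is determined by its weight measure, so this identifies $V$.
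\end{proof}

\section{The order of a partition}\label{sec:order}

\subsection{Finding a center with no heavy cell}

\begin{lemma}\label{lem:balance}
Let $\Omega$ have order at least $q$ on $C$, with $\delta$ as in Definition \ref{def:order}. Let $w_1,\ldots,w_N\geq0$ be continuous functions on $C$ with $\sum_iw_i\leq1$ and $w_i\leq1/q$ on $C\setminus K_i^\delta$. Then $\max_iw_i(x)\leq1/q$ for some $x\in C$.
\end{lemma}

\begin{proof}
The relatively open sets $O_i:=\{w_i>1/q\}$ satisfy $O_i\subset K_i^\delta$, and no point belongs to $q$ of them. Hence they do not cover $C$.
\end{proof}

\begin{corollary}\label{cor:balance}
If $\Omega$ has order at least $q$ on $C$, then for all small $r>0$ there is a point $x_r\in C$ with $\max_i\gamma_{x_r,r}(\Omega_i)\leq1/q$.
\end{corollary}

\begin{proof}
If $x\notin K_i^\delta$, then $\Omega_i\cap B(x,\delta)$ is null, and so $\gamma_{x,r}(\Omega_i)\leq\gamma(\{|y|\geq\delta/r\})$. This is at most $1/q$ for small $r$. Apply Lemma \ref{lem:balance} with $w_i(x)=\gamma_{x,r}(\Omega_i)$.
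\end{proof}

\subsection{A degree criterion}

We now give a version of the classical degree argument behind Lebesgue's covering theorem. Let $\overline B^m$ be the closed unit ball of $\R^m$. Fix a continuous map $\varphi:\overline B^m\to U$ and vectors $c_1,\ldots,c_N\in\R^m$ so that:
\begin{equation}\label{eq:avoid}
0\notin\conv\{c_i\;;\;\varphi(z)\in K_i\}\qquad\forall z\in\Sp^{m-1}.
\end{equation}
By compactness, for all small $\delta>0$ the origin also lies outside
\[
P_\delta(z):=\conv\{c_i\;;\;\varphi(z)\in K_i^\delta\}\qquad\forall z\in\Sp^{m-1}.
\]
Continuous maps $f:\Sp^{m-1}\to\R^m$ with $f(z)\in P_\delta(z)$ exist by a partition of unity, and any two are linearly homotopic in $\R^m\setminus\{0\}$. Their common degree is denoted by $\deg(\varphi,c)$.

\begin{lemma}\label{lem:degree}
If $\deg(\varphi,c)\neq0$, then $\Omega$ has order at least $m+1$ on $\varphi(\overline B^m)$. In particular, this is the case whenever:
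\begin{equation}\label{eq:outward}
z\in\Sp^{m-1}\ \text{ and }\ \varphi(z)\in K_i\quad\Longrightarrow\quad\scalar{c_i,z}>0.
\end{equation}
\end{lemma}

\begin{proof}
Take $\delta$ as above. Suppose that relatively open sets $O_i\subset K_i^\delta$ cover $\varphi(\overline B^m)$, and that no point belongs to $m+1$ of them. Let $\{\psi_i\}$ be a subordinate partition of unity, and define $f:=\sum_i(\psi_i\circ\varphi)\,c_i$ on $\overline B^m$.

On $\Sp^{m-1}$ we have $f(z)\in P_\delta(z)$. Since the degree is non-zero, $f(\overline B^m)$ contains a neighborhood of the origin. On the other hand, $f(\overline B^m)$ lies in a finite union of convex hulls of at most $m$ points, which is a null set. This contradiction proves the first assertion.

Condition \eqref{eq:outward} implies \eqref{eq:avoid}, and by compactness it persists with $K_i^\delta$ in place of $K_i$ for small $\delta$. Any $f$ with $f(z)\in P_\delta(z)$ then satisfies $\scalar{f(z),z}>0$, and so has degree $1$.
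\end{proof}

For a $q$-simplicial partition, \eqref{eq:outward} holds with $c_i=a_i$ and $\varphi$ the inclusion of the unit ball of $\mathrm{span}\{a_i\}$. Composing $\varphi$ with a homeomorphism, we see that any partition whose closed cells are homeomorphic images of these, under a single homeomorphism of $\R^n$, has order at least $q$ on some compact set.

\subsection{A parity criterion in $\R^4$}

A partition of $\Sp^3$ is called \emph{topologically Plateau} if every point is either interior to one closed cell, or has a chart in which the closed cells are those of a $p$-simplicial partition of $\R^3$ near the origin, with $p\leq4$ distinct labels.

\begin{lemma}\label{lem:parity}
Suppose that four closed cells of a topologically Plateau partition of $\Sp^3$ have an odd number of common points. Then the cone over this partition has order at least $5$ on $\overline B^4$.
\end{lemma}

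\begin{proof}
Label the four cells $1,\ldots,4$. Let $a_1,\ldots,a_5$ be a centered regular simplex in $\R^4$. Set $c_i=a_i$ for $i\leq4$ and $c_i=a_5$ for $i\geq5$, and let $\varphi$ be the inclusion. No point of $\Sp^3$ belongs to five closed cells, so \eqref{eq:avoid} holds.

For small $\delta$, put $d_i:=\dist(\cdot,K_i)$, $\psi_i:=(\delta-d_i)_+$ and $f:=\sum_i\psi_ic_i$ on $\Sp^3$. Then $\deg(\varphi,c)$ is the degree of $f/|f|$. The vector $f$ is a positive multiple of $-a_5$ if and only if:
\[
\psi_1=\psi_2=\psi_3=\psi_4>\sum_{i\geq5}\psi_i.
\]
Since $\max_i\psi_i=\delta$ everywhere, for small $\delta$ this happens exactly at the common points of $K_1,\ldots,K_4$.

It remains to see that each such point has local degree $\pm1$. Let $\bar a_1,\ldots,\bar a_4$ be the projections of $a_1,\ldots,a_4$ onto $a_5^\perp$. They form a centered regular tetrahedron, and near the point the projection of $f$ onto $a_5^\perp$ is $-\sum_{i\leq4}d_i\bar a_i$. Choose a chart $z\in a_5^\perp$ in which $K_i$ is the zero set of
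\[
d_i'(z):=\max_j\scalar{\bar a_j,z}-\scalar{\bar a_i,z}.
\]
For $z\neq0$, every convex combination of $(d_i)_{i\le 4}$ and $(d_i')_{i\le 4}$ has both a zero entry and a positive entry, so the corresponding combination of the $\bar a_i$ does not vanish. The local degree is therefore, up to sign, that of $-\sum_id_i'(z)\bar a_i=\sum_i\scalar{\bar a_i,z}\bar a_i$, which is a positive multiple of $z$.

Thus $\deg(\varphi,c)$ is odd, and Lemma \ref{lem:degree} applies.
\end{proof}

\section{Proof of the density bounds}\label{sec:density}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Combine Corollaries \ref{cor:balance} and \ref{cor:entire}. Conversely, a translate of a $q$-simplicial film has $\Theta_V(\infty)=\Theta_q$.
\end{proof}

We will use the following observation. At a point lying in exactly $p\geq2$ closed cells of a $q$-simplicial film, the film coincides locally with a translate of a $p$-simplicial one, and so has density $\Theta_p$. Hence the density equals $\Theta_q$ only on $\{a_1,\ldots,a_q\}^\perp$, and translations along this subspace preserve the film. Consequently:
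\begin{equation}\label{eq:center}
\begin{array}{c}\text{a translate of a $q$-simplicial film with density $\geq\Theta_q$ at the origin}\\ \text{is itself $q$-simplicial.}\end{array}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Let $c_i$ be the inner normal of the half-space containing $K_i\setminus\{0\}$. Then \eqref{eq:outward} holds for the inclusion of $\overline B^n$, so the order is at least $n+1$. For a cone we have $\Theta_V(0)=\Theta_V(\infty)$, and the assertion follows from Theorem \ref{thm:main} (ii) and \eqref{eq:center}.
\end{proof}

\begin{definition}
A point $x\in U$ is $q$-balanced if there are $x_j\to x$ and $r_j\to0$ with $\max_i\gamma_{x_j,r_j}(\Omega_i)\leq1/q$ for all $j$.
\end{definition}

By Corollary \ref{cor:balance} and compactness, any compact set on which the order is at least $q$ contains a $q$-balanced point. Theorem \ref{thm:main} (i) is therefore a consequence of the next proposition together with Proposition \ref{prop:rigid} below.

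\begin{proposition}\label{prop:balanced}
Let $x$ be a $q$-balanced point of a film, $2\leq q\leq n+1$. Then $\Theta_V(x)\geq\Theta_q$. If equality holds, then every subsequential limit of $(V^{x_j,r_j},\Omega^{x_j,r_j})$ is $q$-simplicial.
\end{proposition}

\begin{proof}
Let $(V',\Omega')$ be a subsequential limit, as provided by Lemma \ref{lem:blowup}. Gaussian measures pass to the limit under $L^1_{loc}$ convergence, so $\gamma(\Omega'_i)\leq1/q$ for all $i$. Corollary \ref{cor:entire} with $z=0$ gives
\[
\Theta_q\leq\Theta_{V'}(\infty)\leq\Theta_V(x),
\]
and identifies the limit in case of equality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:foam}]
Choose coordinates in which the disc is $R\overline B^{q-1}\times\{0\}$, and set $\varphi(z):=(Rz,0)$. Restrict the partition to an open ball $U$ containing the disc; only finitely many cells meet $U$.

For each non-empty $K_i$, let $c_i$ be the projection onto $\R^{q-1}$ of one of its points. If $|z|=1$ and $\varphi(z)\in K_i$, then $|c_i-Rz|\leq D$, and so $\scalar{c_i,z}\geq R-D>0$. By Lemma \ref{lem:degree} the order on the disc is at least $q$, so the disc contains a $q$-balanced point. Proposition \ref{prop:balanced} gives the first assertion.

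Applying it to all parallel discs shows that $\{\Theta_V\geq\Theta_q\}$ projects onto $\R^{n+1-q}$, which gives the dimension bound.
\end{proof}

\section{Tangent films at points of least density}\label{sec:rigidity}

Proposition \ref{prop:balanced} describes the film at the scales $r_j$ and about the moving centers $x_j$. These scales may be much smaller than $|x_j-x|$, so it does not yet describe any tangent film at $x$. We close this gap by a continuity argument in the scale.

Fix $N$ and $q$. For $N$-tuples of Borel subsets of $\R^n$, put:
\[
d(\Omega,\Omega'):=\sum_{i=1}^N\gamma(\Omega_i\triangle\Omega_i').
\]
Let $\Sim$ be the set of $q$-simplicial $N$-partitions. It is compact with respect to $d$.

\begin{lemma}[Isolation]\label{lem:isolation}
There is an $\eta_0=\eta_0(n,N,q)>0$ with the following property. If $(V,\Omega)$ is a stationary film in $\R^n$ with $\Theta_V(\infty)\leq\Theta_q$ and $d(\Omega,\Sim)\leq\eta_0$, then it is a translate of a $q$-simplicial film.
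\end{lemma}

\begin{proof}
Choose $S\in\Sim$ with $d(\Omega,S)\leq\eta_0$, and label its non-null cells $1,\ldots,q$. On $W:=\mathrm{span}\{a_1,\ldots,a_q\}$ consider the convex function
\[
h(z):=\int\max_{i\leq q}\scalar{a_i,z+y}\,d\gamma(y)\;,\qquad\text{for which}\quad\nabla h(z)=\sum_{i\leq q}\gamma_{z,1}(S_i)\,a_i.
\]
By Jensen's inequality $h(z)\geq\max_i\scalar{a_i,z}$, which tends to infinity with $|z|$ on $W$. Hence there is an $R=R(q)$ so that:
\[
\scalar{\nabla h(z),z}\geq h(z)-h(0)\geq1\qquad\forall z\in W,\ |z|=R.
\]

The Cauchy--Schwarz inequality gives $\gamma_{z,1}(E)\leq e^{|z|^2/2}\gamma(E)^{1/2}$ for every Borel set $E$. So for $|z|\leq R$:
\begin{equation}\label{eq:close}
\sum_{i=1}^N|\gamma_{z,1}(\Omega_i)-\gamma_{z,1}(S_i)|\leq e^{R^2/2}\sqrt{N\eta_0}.
\end{equation}
Choose $\eta_0$ so that the right-hand side is less than $\min(1/R,1/q)$. Then the continuous field $z\mapsto\sum_{i\leq q}\gamma_{z,1}(\Omega_i)a_i$ on $W$ points outward along $\{|z|=R\}$. By Brouwer's theorem it vanishes at some $z\in W$ with $|z|<R$.

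The only linear relation among the $a_i$ is $\sum_ia_i=0$. Hence the numbers $\gamma_{z,1}(\Omega_i)$, $i\leq q$, are all equal, and so are at most $1/q$. For $i>q$ the same bound follows from \eqref{eq:close}. The equality case of Corollary \ref{cor:entire} concludes the proof.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $x$ be a $q$-balanced point of a film, $2\leq q\leq n+1$, with $\Theta_V(x)=\Theta_q$. Then every tangent film at $x$ is $q$-simplicial.
\end{proposition}

\begin{proof}
Set $E(y,s):=d(\Omega^{y,s},\Sim)$, which is continuous in $(y,s)$. By Proposition \ref{prop:balanced}, we may pass to a subsequence along which $(V^{x_j,r_j},\Omega^{x_j,r_j})$ converges to a $q$-simplicial film. The limit measure gives no mass to spheres, so:
\begin{equation}\label{eq:small-scale}
E(x_j,r_j)\to0\qquad\text{and}\qquad\theta_V(x_j,\rho r_j)\to\Theta_q\quad\forall\rho>0.
\end{equation}

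We claim that $E(x,s)\to0$ as $s\to0$. If not, there are $\eta\in(0,\eta_0]$ and $t_k\to0$ with $E(x,t_k)>\eta$. For each $k$, choose $j=j(k)\geq k$ so large that:
\[
r_j<t_k\;,\qquad E(x_j,r_j)<\eta<E(x_j,t_k).
\]
By continuity, there is an $s_k\in(r_j,t_k)$ with $E(x_j,s_k)=\eta$. By Lemma \ref{lem:blowup}, a subsequence of the rescalings at $(x_{j(k)},s_k)$ converges to a stationary film $(V',\Omega')$ in $\R^n$ with:
\[
\Theta_{V'}(\infty)\leq\Theta_q\;,\qquad d(\Omega',\Sim)=\eta.
\]
By Lemma \ref{lem:isolation}, this film is a translate of a $q$-simplicial one.

For every $\rho>0$, monotonicity and \eqref{eq:small-scale} give:
\[
\theta_V(x_{j(k)},\rho s_k)\geq e^{-\Lambda\rho s_k}\,\theta_V(x_{j(k)},\rho r_{j(k)})\longrightarrow\Theta_q.
\]
Thus $\|V'\|(\overline B(0,\rho))\geq\Theta_q\,\omega_{n-1}\rho^{n-1}$ for all $\rho$, and so $\Theta_{V'}(0)\geq\Theta_q$. Now \eqref{eq:center} yields $\Omega'\in\Sim$. This contradicts $\eta>0$ and proves the claim.

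Consequently, any tangent film $(V'',\Omega'')$ at $x$ has $\Omega''\in\Sim$. It also has $\Theta_{V''}(\infty)\leq\Theta_q$ by Lemma \ref{lem:blowup}, so Corollary \ref{cor:entire} with $z=0$ shows that it is $q$-simplicial.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Proof of the Willmore inequality}\label{sec:Willmore}

We now replace the Gaussian measures by the round metrics in the conformal class of $\Sp^3$. For $\xi$ in the open unit ball of $\R^4$, set:
\[
g_\xi:=\frac{1-|\xi|^2}{(1-\scalar{\xi,p})^2}\;g_{\Sp^3}\;,\qquad p\in\Sp^3.
\]
This is the pull-back of the round metric by a M\"obius transformation. In the stereographic coordinate $x\in\R^3$, given by $p=(2x,|x|^2-1)/(1+|x|^2)$, it equals $\rho_\xi^2|dx|^2$, where:
\[
\rho_\xi(x)=\frac{2h}{h^2+|x-a|^2}\;,\qquad a=\frac{(\xi_1,\xi_2,\xi_3)}{1-\xi_4}\;,\qquad h=\frac{\sqrt{1-|\xi|^2}}{1-\xi_4}.
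\]
Let $\nu_\xi$ be the volume measure of $g_\xi$, normalized to have mass one. We identify the cells $\Omega_i$ with their lifts to $\Sp^3$.

\begin{lemma}\label{lem:Mobius-balance}
Under the hypothesis of Theorem \ref{thm:Willmore}, there is a $\xi$ with $\max_i\nu_\xi(\Omega_i)\leq1/5$.
\end{lemma}

\begin{proof}
Let $\hat K_i$ be the closed cells of $\hat\Omega$, and let $\delta\in(0,1)$ be as in Definition \ref{def:order}. As $s\to1$, the density of $\nu_{sp}$ tends to zero outside $B(p,\delta)$, uniformly in $p\in\Sp^3$. Fix $s<1$ for which this complement has measure at most $1/5$, and define on $\overline B^4$:
\[
\xi(y):=\frac{s\,y}{\max(|y|,\delta)}\;,\qquad w_i(y):=\nu_{\xi(y)}(\Omega_i).
\]

Suppose that $\dist(y,\hat K_i)\geq\delta$. If $\Omega_i$ is null, then $w_i(y)=0$. Otherwise $0\in\hat K_i$, so $|y|\geq\delta$ and $\xi(y)=sp$ with $p=y/|y|$. Since $\hat K_i$ is a cone and $|y|\leq1$, we have $\dist(p,\hat K_i)\geq\delta$, and therefore $w_i(y)\leq1/5$. The assertion follows from Lemma \ref{lem:balance}.
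\end{proof}

The next lemma is the conformal area bound of Li--Yau \cite{LY}. We include the short proof for varifolds.

\begin{lemma}\label{lem:LY}
For every $\xi$, writing $X:=\nabla\log\rho_\xi$ and $X^\perp$ for its component normal to $V$:
\[
\int\rho_\xi^2\,d\|V\|=\frac14\int|H|^2\,d\|V\|-\int\Big|X^\perp-\frac H2\Big|^2\,d\|V\|.
\]
\end{lemma}

\begin{proof}
Put $u:=h^2+|x-a|^2$, so that $X=-2(x-a)/u$. For any $2$-plane $P$:
\[
\dv_PX=-\frac4u+\frac{4|x-a|^2}{u^2}-|X^\perp|^2=-\rho_\xi^2-|X^\perp|^2.
\]
Integrating against $V$, which has compact support, gives:
\[
\int\rho_\xi^2\,d\|V\|=\int\big(\scalar{H,X}-|X^\perp|^2\big)\,d\|V\|.
\]
The mean curvature of an integral varifold is almost everywhere normal to it \cite[Chapter 5]{BrakkeMCF}. Hence $\scalar{H,X}=\scalar{H,X^\perp}$, and it remains to complete the square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Willmore}]
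Take $\xi$ from Lemma \ref{lem:Mobius-balance}, and let $\Phi$ be a M\"obius transformation of $\Sp^3$ which pulls back the round metric to $g_\xi$. The partition $\Phi(\Omega)$ has normalized volumes at most $1/5$ and total interface area $\int\rho_\xi^2\,d\mu_\Omega$.

As in \cite[Section 1.1]{MNPlateau}, we pass to the cone $\Omega^*$ over $\Phi(\Omega)$ in $\R^4$. Its Gaussian measures are the normalized volumes. By \eqref{eq:average}, $G(\Omega^*)$ is the interface area divided by $4\pi$. Proposition \ref{prop:light} and Lemma \ref{lem:LY} now give:
\[
4\pi\Theta_5\;\leq\;\int\rho_\xi^2\,d\mu_\Omega\;\leq\;\int\rho_\xi^2\,d\|V\|\;\leq\;\frac14\int|H|^2\,d\|V\|.
\]
Equality in the first step makes $\Omega^*$ a $5$-simplicial partition, so that $\Omega$ is a standard quadruple bubble. Equality in the second gives $\|V\|=\mu_\Omega$.

Conversely, let $\Omega$ be a standard quadruple bubble and $\|V\|=\mu_\Omega$. Choose $\xi$ so that $\Phi(\Omega)$ is the trace of a simplicial partition. Then $\int\rho_\xi^2\,d\mu_\Omega=4\pi\Theta_5$. The interfaces meet at $120^\circ$ and are totally geodesic for $g_\xi$, so the conformal transformation law for mean curvature gives $H=2X^\perp$. By Lemma \ref{lem:LY}, equality holds.
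\end{proof}

\section{Concluding Remarks}

\subsection{Partitions which are not films}

Corollary \ref{cor:balance} and Proposition \ref{prop:light} make no use of the mean curvature. If any partition of $\R^n$ has order at least $q$ on a compact set $C$, where $2\leq q\leq n+1$, they show that:
\[
\sup_{x\in C}\,G_{\mu_\Omega}(x,r)\geq\Theta_q\qquad\text{for all small }r>0.
\]
In particular, the entropy of its interfaces in the sense of \cite{CM} is at least $\Theta_q$. The bound on the mean curvature was needed only to pass from this estimate to the density at a point or at infinity.

\subsection{Meetings which are not forced}

Our argument gives nothing when the cells meet in a way that a small perturbation can undo. We do not know the answer to either of the following.

\begin{question}
Does every stationary cone with $q$ non-null cells have density at least $\Theta_q$? Is this true at least for area-minimizing cones?
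\end{question}

\begin{question}
Does the inequality of Theorem \ref{thm:Willmore} hold for every cluster in $\R^3$ which obeys Plateau's laws and has at least four bounded non-null cells?
\end{question}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K.~Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem{BW} J.~Bernstein and L.~Wang. Lower bounds on density for topologically nontrivial minimal cones up to dimension six. Preprint, 2024.

\bibitem{BrakkeMCF} K.~A.~Brakke. \emph{The Motion of a Surface by its Mean Curvature}. Princeton University Press, 1978.

\bibitem{BrakkeCubes} K.~A.~Brakke. Minimal cones on hypercubes. \emph{J. Geom. Anal.} 1 (1991), 329--338.

\bibitem{CM} T.~H.~Colding and W.~P.~Minicozzi II. Generic mean curvature flow I: generic singularities. \emph{Ann. of Math.} 175 (2012), 755--833.

\bibitem{CES} M.~Colombo, N.~Edelen and L.~Spolaor. The singular set of minimal surfaces near polyhedral cones. \emph{J. Differential Geom.} 120 (2022), 411--503.

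\bibitem{Hersch} J.~Hersch. Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes. \emph{C. R. Acad. Sci. Paris} 270 (1970), A1645--A1648.

\bibitem{IW} T.~Ilmanen and B.~White. Sharp lower bounds on density for area-minimizing cones. \emph{Camb. J. Math.} 3 (2015), 1--18.

\bibitem{LM} G.~Lawlor and F.~Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.} 166 (1994), 55--83.

\bibitem{LY} P.~Li and S.-T.~Yau. A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces. \emph{Invent. Math.} 69 (1982), 269--291.

\bibitem{LWWXZ} C.~Lu, Gaoming Wang, Guofang Wang, C.~Xia and X.~Zhang. L\'evy--Gromov isoperimetric inequalities for clusters. arXiv:2612.38858.

\bibitem{Maggi} F.~Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.

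\bibitem{MNGauss} E.~Milman and J.~Neeman. The Gaussian double-bubble and multi-bubble conjectures. \emph{Ann. of Math.} 195 (2022), 89--206.

\bibitem{MNPlateau} E.~Milman and J.~Neeman. Plateau bubbles and the quintuple bubble theorem on $\Sp^n$. arXiv:2307.08164.

\bibitem{SimonGMT} L.~Simon. \emph{Lectures on Geometric Measure Theory}. Australian National University, 1983.

\bibitem{SimonCyl} L.~Simon. Cylindrical tangent cones and the singular set of minimal submanifolds. \emph{J. Differential Geom.} 38 (1993), 585--652.

\bibitem{Taylor} J.~E.~Taylor. The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces. \emph{Ann. of Math.} 103 (1976), 489--539.

\bibitem{Wang} Z.~Wang. Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue. arXiv:2612.10723.

\end{thebibliography}

\end{document}
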